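# On Convergence to Equilibrium Distribution for a Free Particle in an Ideal Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Rayleigh gas in $\mathbb R^d$: a ball of mass $M$ collides elastically with an infinite ideal gas of point atoms of mass 1. The mass and the density are fixed, and the ball is not confined. We study the distribution $\mu_t$ of the state seen from the ball. The main result is the Kolmogorov property of the equilibrium dynamics for $d\ge2$, and for $d=1$, $M>1$. It gives convergence of $\mu_t$ to the Gibbs distribution for every absolutely continuous initial measure. For $d\ge3$ the dynamics is Bernoulli, and the convergence holds locally in total variation. We also show that the mean square displacement lies between $ct$ and $Ct^{1+K/M}$, with an absolute constant $K$. The proofs combine a dual description of the trajectory, dispersion of the free flow, and a Hopf argument in which very fast atoms steer the ball.

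## 1 Introduction

This paper concerns the approach to equilibrium in the simplest mechanical model of a Brownian particle. A ball, called the *molecule*, is immersed in an infinite gas of non-interacting *atoms*. The motion is deterministic, and only the initial state is random. The gas should act as a thermostat. Thus the distribution $\mu_t$ of the state seen from the molecule should converge to the Gibbs distribution:
$$\mu_t\to\mu,\qquad t\to\infty. \tag{1.1}$$
The difficulty is memory. An atom may return to the molecule after an arbitrarily long time, and the molecule leaves behind a swept region which it may visit again.

Earlier results avoid this memory in one of three ways.

- For $d=1$ and equal masses, collisions merely exchange velocities, and the model reduces to the ideal gas [Sp, Si, AGL].
- In the heavy-mass limit recollisions disappear, and the velocity becomes an Ornstein–Uhlenbeck process [Ho, DGL].
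- The molecule can be restrained. Ergodic properties are known when it is confined to an interval [GLR] or held by a constant force against a semi-infinite gas [BPPSS]. They are also known for a rod moving along a line, which every atom leaves in a bounded time [BS].

The closest result is due to Erdős and Tuyen [ET]. They proved convergence to equilibrium and the Bernoulli property in several dimensions, for a molecule confined by a barrier which the atoms cross freely. For the free molecule with $d=1$, diffusive bounds on the displacement were obtained in [SS, ST]. To our knowledge, even ergodicity has remained open for the free molecule, apart from the case $d=1$, $M=1$.

We prove (1.1) and the Kolmogorov property for the free molecule at every density, for every mass if $d\ge2$ and for $M>1$ if $d=1$. For $d\ge3$ we prove the Bernoulli property. We also bound the displacement from both sides. The central limit theorem for the displacement is not proved here.

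The starting point is the idea of Dudnikova, Komech, Kopylova and Suhov [DKKS] for the Klein–Gordon equation. They express an observation at time $t$ through the initial data by means of a dual solution. Dispersion spreads this solution over space, so that spatial independence of the data turns into convergence in time. In our nonlinear problem the dual object is a random set: the set $S_t$ of initial positions and velocities whose free trajectories approach the molecule before time $t$. The observed motion depends only on the atoms in $S_t$, and the gas outside $S_t$ is still Poisson.

The proof of (1.1) has three steps.

**I.** Consider an observable that can be read both from the remote past and from the remote future. It does not change when we add an atom which escapes to infinity in one of the two time directions.

**II.** Very fast atoms escape in both directions, and we use them to give the molecule any velocity. Hence the observable does not depend on that velocity.

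**III.** A very fast molecule expels the nearest atom, which then escapes. Hence the observable depends on no finite set of atoms, and it is constant by spatial independence.

Step I is a form of Hopf's argument; see [Co] for its use in proving mixing. A Hopf-type argument was recently applied to the KdV equation with white noise data [ZL]. Steering by specially chosen atoms is in the spirit of the irreducibility arguments of [GLR, ET]. Here the atoms are so fast that no recurrence estimate is needed.

The role of the dimension is as follows. The free trajectories which approach the molecule near both times $-s$ and $t$ have measure $O((s+t)^{-d})$, whatever the shape of the molecule's path. This is integrable over $s,t\ge1$ exactly when $d\ge3$. In that case an independent past and future can be joined into one trajectory with positive probability, which leads to the Bernoulli property.

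Spatial independence cannot simply be dropped. A mixture of Gibbs measures with two different densities is invariant but not ergodic.

The results are stated in Section 2. Theorem A is proved in Sections 3–5. Section 6 treats the dual sets, which are used for Theorem B in Section 7 and for Theorem C in Section 8. The dynamics is constructed in Appendix A.

## 2 Main results

### 2.1 Notation

The molecule has radius 1 and mass $M$. The atoms have mass 1, and the temperature is 1. Let $\Lambda=\mathbb R^d\times\mathbb R^d$, with points $z=(x,v)$, and fix $\rho>0$. Set
$$\lambda(dz)=\rho\,(2\pi)^{-d/2}e^{-|v|^2/2}\,dx\,dv .$$

The phase space $\mathcal H$ consists of pairs $Y=(V,\xi)$. Here $V$ is the velocity of the molecule and $\xi\subset\{|x|\ge1\}\times\mathbb R^d$ is the set of atoms, finite over each bounded region of space. Positions are measured from the centre of the molecule, and velocities in the laboratory frame. Convergence in $\mathcal H$ means convergence of $V$ and vague convergence of $\xi$ on $\{|x|>1\}\times\mathbb R^d$. We write $Y+y$ for the state with a finite set $y$ of atoms added.

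Under the Gibbs measure $\mu$, the velocity $V$ is *Maxwellian*, that is, $N(0,M^{-1}I)$. The gas $\xi$ is an independent Poisson process with intensity $\lambda$ on $\{|x|>1\}$.

All particles move freely between collisions. Suppose an atom touches the molecule at relative position $n$, $|n|=1$, with $w=(V-v)\cdot n>0$. The velocities then become
$$V'=V-\frac{2w}{M+1}\,n,\qquad v'=v+\frac{2Mw}{M+1}\,n. \tag{2.1}$$
A *solution* has finitely many collisions in each bounded time interval, each with a single atom and with $w>0$. It is unique if it exists, by induction on the collisions. We denote the path of the centre by $X(t)$, with $X(0)=0$, and take velocities right-continuous.

**Proposition 2.1.** *For $\mu$-almost every $Y$ the solution exists for all $t\in\mathbb R$. The resulting flow $U(t)$ preserves $\mu$.*

This is well known (cf. [Ho, DGL]), and a proof is given in Appendix A. Reversing all velocities preserves $\mu$ and reverses time.

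### 2.2 Random solutions

Given an initial measure $\mu_0\ll\mu$, set $\mu_t(B)=\mu_0(U(-t)B)$. We call a random state *admissible* if its law is absolutely continuous with respect to $\mu$.

We use the Mecke formula [LP, Ch. 4]. For a Poisson process $\eta$ with intensity $\lambda$ and $G\ge0$,
$$E\sum_{z_1,\dots,z_k\in\eta\ \text{distinct}}G\big(z_1,\dots,z_k,\ \eta\setminus\{z_1,\dots,z_k\}\big)=\int EG(z_1,\dots,z_k,\eta)\,d\lambda^k .$$
If $Y$ is admissible, so is $U(t)Y$. By the Mecke formula, so is $Y+y$ whenever the atoms of $y$ have a joint conditional density given $Y$. By Birkhoff's theorem, almost surely
$$m(Y):=\sup_{t\ne0}|X(t)|/|t|<\infty. \tag{2.2}$$

For $\eta\subset\Lambda$, $t\in\mathbb R$ and $q\in\mathbb R^d$, put
$$\eta_{t,q}=\{(x+tv-q,\,v):\ (x,v)\in\eta,\ |x+tv-q|>1\}.$$
Suppose $\eta$ is Poisson with intensity $\lambda$, the pair $(V,q)$ is independent of $\eta$, and $V$ is Maxwellian. Then $(V,\eta_{t,q})$ has law $\mu$, because free motion and translations preserve $\lambda$.

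### 2.3 Mixing coefficients

For $R>1$ let $Y^R(t)$ consist of the velocity $V(t)$ and the atoms of $U(t)Y$ with $|x|<R$. Let $\mathcal F^R_{\le t}$ and $\mathcal F^R_{\ge t}$ be generated by $Y^R(s)$ for $s\le t$ and $s\ge t$ respectively. Let $\mu_\Delta$ be the law of the pair $(Y,Y)$ when $Y\sim\mu$. The coefficient of absolute regularity is
$$\beta_R(t)=\sup\big\{|\mu_\Delta(C)-(\mu\otimes\mu)(C)|:\ C\in\mathcal F^R_{\le0}\otimes\mathcal F^R_{\ge t}\big\}.$$

### 2.4 Assumptions and results

The density $\rho>0$ is arbitrary. We assume:

**E.** Either $d\ge2$ and $M>0$, or $d=1$ and $M>1$.

**Theorem A.** *Let **E** hold. Then*

*i) $U(t)$ is a Kolmogorov automorphism of $(\mathcal H,\mu)$ for each $t\neq0$, and the flow is mixing.*

*ii) If $\mu_0\ll\mu$, then $\mu_t(B)\to\mu(B)$ as $t\to\pm\infty$ for every Borel set $B$.*

*iii) $X(t)/t\to0$ almost surely as $t\to\pm\infty$.*

**Theorem B.** *Let $d\ge3$, $M>0$ and $R>1$. Then*

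*i) $\beta_R(t)\to0$ as $t\to\infty$.*

*ii) If $\mu_0\ll\mu$, then $\sup_{B\in\mathcal F^R_{\ge0}}|\mu_t(B)-\mu(B)|\to0$ as $t\to\infty$.*

*iii) $U(t)$ is a Bernoulli automorphism for each $t\ne0$.*

**Theorem C.** *There is an absolute constant $K$ with the following property. For $d\ge2$ and $M>0$ there are $c,C>0$, depending on $d,M,\rho$, such that under $\mu$*
$$ct\le E|X(t)|^2\le Ct^{1+K/M},\qquad t\ge1 .$$

### 2.5 Remarks on the conditions

i) The restriction $M>1$ for $d=1$ is used only in Lemma 4.1, where an atom must rebound from the molecule. We do not treat $d=1$, $M<1$.

ii) The upper bound in Theorem C improves on the trivial bound $Ct^2$ when $M>K$. We have not optimized $K$.

## 3 Reduction to the common tail

Let $\mathcal T_R$ consist of the events which, for every $t$, coincide mod $\mu$ with an event of $\mathcal F^R_{\ge t}$ and also with an event of $\mathcal F^R_{\le-t}$. This $\sigma$-algebra is invariant under the flow.

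**Proposition 3.1.** *Under **E**, the $\sigma$-algebra $\mathcal T_R$ is $\mu$-trivial for every $R>1$.*

**Proof of Theorem A.** We use two facts from the Rokhlin–Sinai theory [Ro]. For an automorphism of a standard probability space, the past and future tails of a finite partition coincide mod 0. If these tails are trivial for an increasing generating sequence of finite partitions, the automorphism is Kolmogorov, and in particular mixing.

Choose such a sequence in which each partition is determined by some $Y^R(0)$. Its tails under $U(t)$ lie in $\mathcal T_R$, so they are trivial by Proposition 3.1. Mixing of the flow follows from that of $U(1)$, because $\{F\circ U(s):0\le s\le1\}$ is compact in $L^2(\mu)$. Assertion ii) follows by approximating $d\mu_0/d\mu$ by bounded functions. Assertion iii) is the ergodic theorem for $V$. $\square$

The proof of Proposition 3.1 uses two lemmas. Call two states *forward asymptotic* if their observations $Y^R(t)$ agree for all large $t$. Define *backward asymptotic* in the same way.

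**Lemma 3.2.** *Let $F$ be bounded and $\mathcal T_R$-measurable, and let $Y,\tilde Y$ be admissible. Then $F(Y)=F(\tilde Y)$ almost surely on the event that $Y,\tilde Y$ are forward or backward asymptotic.*

**Proof.** Outside one $\mu$-null set, for every integer $n$, the function $F$ equals a function of $(Y^R(t))_{t\ge n}$ and also a function of $(Y^R(t))_{t\le-n}$. Both states avoid this null set almost surely. $\square$

**Lemma 3.3.** *Let $Y_n\to Y$ in probability, where all these states have law $\mu$. Then $F(Y_n)\to F(Y)$ in probability for every bounded measurable $F$.*

**Proof.** Approximate $F$ in $L^1(\mu)$ by bounded continuous functions. The error is the same for all $n$. $\square$

In particular, $F_t:=F\circ U(t)\to F$ in probability as $t\to0$, under the law of any admissible state.

## 4 Fast atoms

Fix $T>0$. Let the following random variables be independent:

- velocities $V,V'$ having densities;
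- a time $s$, uniform on $(0,T)$;
- a standard Gaussian vector $\theta$;
- a number $\varepsilon$, uniform on $(0,T)$ if $d=1$ and equal to $0$ if $d\ge2$.

Put $q=sV+(T-s)V'+\varepsilon$. For $d\ge2$ let $\gamma$ be the path from $0$ to $q$ with velocity $V$ on $[0,s]$ and $V'$ on $[s,T]$.

Call $\gamma_-,\gamma_+$ *continuations* if they are continuous paths on $(-\infty,0]$ and $[T,\infty)$ such that
$$\sup_{t<0}\frac{|\gamma_-(t)|}{|t|}<\infty,\qquad\sup_{t>T}\frac{|\gamma_+(t)-q|}{t-T}<\infty .$$

**Lemma 4.1.** *Let **E** hold. For each integer $u\ge1$ there is a set $y_u$ of one or two atoms, determined by the variables above and having a conditional density given $V$. Almost surely, for any continuations $\gamma_\pm$ and any $R$, the following holds for all sufficiently large $u$.*

*i) Let the molecule start with velocity $V$, and let $y_u$ be the only atoms. At time $T$ the molecule is at $q$ with velocity $V'$, and $|X(t)|\le T(|V|+|V'|+1)$ on $[0,T]$. If $d\ge2$, then $X=\gamma$ on $[0,T]$.*

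*ii) Continued freely to $t\le0$ and to $t\ge T$, these atoms stay at distance greater than $R$ from $\gamma_-(t)$ and $\gamma_+(t)$ respectively.*

**Proof.** *Step 1: $d\ge2$.* Set
$$n=\frac{V-V'}{|V-V'|},\qquad w=\frac{M+1}2|V-V'|,\qquad v=V-wn+u\theta_\perp ,$$
where $\theta_\perp\neq0$ is the projection of $\theta$ on $n^\perp$. Take the atom with velocity $v$ which is at $\gamma(s)+n$ at time $s$. By (2.1) it changes $V$ into $V'$.

Given $V$, the triple $(s,n,v)$ has a density. These are the usual collision coordinates for the initial point of the atom, with Jacobian $w>0$. Hence that point has a density.

At time $s+r\in[0,T]$ the squared distance from the atom to $\gamma$ is
$$(1+w|r|)^2+r^2u^2|\theta_\perp|^2 .$$
So there is no other collision, and i) holds.

Let $\Gamma$ be the concatenation of $\gamma_-,\gamma,\gamma_+$. Then $|\Gamma(t)-\Gamma(s)|\le m|t-s|$ for all $t$, with a finite $m$ independent of $u$. The speed of the atom is at least $u|\theta_\perp|-C$ both before and after the collision. Its distance from $\Gamma(t)$ is therefore at least
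$$(u|\theta_\perp|-C-m)|t-s|-1 .$$
Outside $(0,T)$ we have $|t-s|\ge\min(s,T-s)$, and ii) follows.

*Step 2: $d=1$, $M>1$.* Put
$$W=u+|V|+|V'|+|\theta|+\frac{\varepsilon}{T-s},\qquad\tau=\frac{\varepsilon}{W-V'}<T-s .$$
The path with velocities $V,W,V'$ on $[0,s]$, $[s,s+\tau]$, $[s+\tau,T]$ ends at $q$ and obeys the bound in i). We realize it by one atom hitting from the left at time $s$ and another hitting from the right at time $s+\tau$. By (2.1), their incoming and outgoing velocities are
$$v_1=V+\tfrac{M+1}2(W-V),\qquad v_1'=V-\tfrac{M-1}2(W-V),$$
$$v_2=W-\tfrac{M+1}2(W-V'),\qquad v_2'=W+\tfrac{M-1}2(W-V').$$
Since $M>1$, we have $v_1,v_2'\to+\infty$ and $v_1',v_2\to-\infty$ as $u\to\infty$.

Given $V$, the initial coordinates $v_1,v_2,x_1,x_2$ determine $W,V',s,\tau$ successively and smoothly. Hence they have a joint density. An atom initially inside the molecule, which is possible only for small $u$, is discarded.

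The concatenated path satisfies, for all $t$ and with $m$ independent of $u$,
$$\Gamma(t)-\Gamma(s)\ge-m|t-s|,\qquad\Gamma(t)-\Gamma(s+\tau)\le m|t-s-\tau| .$$
Viewed from its collision time, in either time direction, the first atom recedes to the left and the second to the right. Their speeds tend to infinity with $u$. This excludes further collisions and gives ii) as in Step 1. $\square$

## 5 Triviality of the common tail

We prove Proposition 3.1. Let $F$ be bounded and $\mathcal T_R$-measurable. So is every $F_t$. Let $\eta$ be Poisson on $\Lambda$ with intensity $\lambda$, independent of all auxiliary variables. Set $\xi=\eta_{0,0}$, and let $A_0$ be the event that $\eta$ has no atom with $|x|\le1$. This event has positive probability and is independent of $\xi$.

*Step 1: $F$ does not depend on $V$.* Use Section 4 with Maxwellian $V,V'$. The states
$$Y=(V,\xi),\qquad Y'=(V',\eta_{T,q})$$
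both have law $\mu$. Let $\gamma_-$ be the past path of $Y$, and let $\gamma_+(t)=q+X(t-T;Y')$. By (2.2) these are continuations.

Let $A_T$ be the event that no freely moving atom of $\eta$ comes within distance $1+T(|V|+|V'|+1)$ of the origin during $[0,T]$. On $A_T$, for large $u$, Lemma 4.1 gives two facts. The state $Y+y_u$ is backward asymptotic to $Y$, and $U(T)(Y+y_u)$ is forward asymptotic to $Y'$. All these states are admissible, and $u$ ranges over a countable set. Lemma 3.2 therefore yields
$$F_T(Y)=F_T(Y+y_u)=F\big(U(T)(Y+y_u)\big)=F(Y')\qquad\text{a.s. on }A_T .$$

As $T\downarrow0$, the events $A_T$ increase to $A_0$ up to a null set, and $Y'\to(V',\xi)$. By Lemma 3.3, $F(V,\xi)=F(V',\xi)$ almost surely on $A_0$. Since $A_0$ is independent of $(V,V',\xi)$, this holds almost surely.

Thus $F(V,\xi)=\bar F(\xi)$ for some $\bar F$. Likewise $F_t(V,\xi)=\bar F_t(\xi)$ for each $t$. These identities hold almost surely for every admissible state, however large its velocity may be.

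*Step 2: removal of the nearest atom.* Let $z=(x,v)$ be independent of $\eta$, with a positive density on $\{|x|>1\}\times\mathbb R^d$. Let $A$ be the event that every atom of $\eta$ is farther from the origin than $x$. We claim that
$$\bar F(\xi+z)=\bar F(\xi)\qquad\text{a.s. on }A. \tag{5.1}$$

Put $n=x/|x|$ and $q_0=x-n$. Given $z$, choose $e$ uniformly in the ball $|e-n|\le1/2$. For small $t>0$, start the molecule with velocity
$$V_t=(q_0+\sqrt t\,e)/t .$$

First consider the molecule and the atom $z$ alone. At time $\sigma t$, before any collision, the relative position of the atom is
$$n+(1-\sigma)q_0-\sigma\sqrt t\,e+O(t).$$
Since $e\cdot n\ge1/2$, for small $t$ they collide at $\sigma=1-O(\sqrt t)<1$, with normal $n'=n+O(\sqrt t)$. This is their only collision, and the velocities are $O(1/t)$. At time $t$ the molecule is therefore at a point $q_t=q_0+O(\sqrt t)$. By (2.1), the atom is then in a relative state $z'=(x',v')$ with
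$$x'\cdot n'>1,\qquad v'\cdot n'\to+\infty\quad(t\to0). \tag{5.2}$$

During $[0,t]$ the whole molecule stays in the ball of radius $|x|+O(\sqrt t)$ about the origin. On $A$, for small $t$, it therefore meets no atom of $\eta$. The gas in $U(t)(V_t,\xi+z)$ is then $\eta_{t,q_t}+z'$. The state $(V_t,\xi+z)$ is admissible, so Step 1 gives
$$\bar F_t(\xi+z)=\bar F(\eta_{t,q_t}+z') \tag{5.3}$$
almost surely on this event.

Take a new independent Maxwellian velocity $V''$. The state $Y''=(V'',\eta_{t,q_t})$ has law $\mu$, since $q_t$ is independent of $\eta$. By (2.2) and (5.2), $v'\cdot n'>m(Y'')$ with probability tending to 1. In that case, for $r\ge0$,
$$\big(x'+rv'-X(r;Y'')\big)\cdot n'>1+r\big(v'\cdot n'-m(Y'')\big).$$
So $z'$ never collides and escapes to infinity, and $Y''+z'$ is forward asymptotic to $Y''$. On the event considered, $Y''+z'$ coincides with an admissible state, namely $U(t)(V_t,\xi+z)$ with its velocity replaced by $V''$. By Lemma 3.2 we may delete $z'$ in (5.3). Letting $t\to0$ and using Lemma 3.3, we obtain
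$$\bar F(\xi+z)=\bar F(\eta_{0,q_0})\qquad\text{a.s. on }A .$$

Now perform the same flight without the atom $z$. On $A$ there is no collision for small $t$, so $\bar F_t(\xi)=\bar F(\eta_{t,\,q_0+\sqrt te})$. In the limit, $\bar F(\xi)=\bar F(\eta_{0,q_0})$ almost surely on $A$. This proves (5.1).

*Step 3: spatial independence.* Let $N\xi$ be $\xi$ with its nearest atom deleted. The event $A$ is the intersection of $A_0$ with the event that $z$ is the nearest atom of $\xi+z$, and $A_0$ is independent of $(\xi,z)$. Hence (5.1) and the Mecke formula give $\bar F(N\xi)=\bar F(\xi)$ almost surely.

By the same formula, the law of $N\xi$ is absolutely continuous with respect to that of $\xi$. We may therefore iterate, and $\bar F(N^k\xi)=\bar F(\xi)$ almost surely for all $k$. Consequently, for each $r$,
$$\bar F(\xi)=\bar F\big(\xi\cap\{|x|>r\}\big)\qquad\text{a.s.}$$
By Kolmogorov's zero–one law, $\bar F$ is constant. $\square$

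## 6 Dual sets and dispersion

Fix $R\ge1$. The *dual set* of a path $\gamma$ on a time interval $I$ is
$$S(\gamma,I)=\{(x,v)\in\Lambda:\ |x+tv-\gamma(t)|\le R\ \text{ for some }t\in I\}.$$

**Lemma 6.1.** *Let $\gamma,\gamma'$ be paths of lengths $\ell,\ell'$ on $I=[j,j+1]$ and $I'=[k,k+1]$. Then, with $C=C(d,\rho,R)$,*
$$\int_{S(\gamma,I)}e^{2|v|}\,d\lambda\le C(1+\ell),\qquad\lambda\big(S(\gamma,I)\cap S(\gamma',I')\big)\le\frac{C(1+\ell)(1+\ell')}{(1+|j-k|)^d}.$$

**Proof.** Cover the ranges of the paths by at most $1+\ell$ and $1+\ell'$ unit balls, and fix one ball from each cover. Consider the trajectories with $n-1\le|v|<n$ which come within $R$ of the first ball during $I$. At time $j$ they lie in a fixed ball of radius $R+1+n$.

If they also come within $R$ of the second ball during $I'$, then at time $k$ they lie in another ball of radius $R+1+n$. Given the position at time $j$, this confines $v$ to a ball of radius $\min\{n,(R+1+n)/|j-k|\}$.

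Free motion preserves $\lambda$, and the velocity density is at most $Ce^{-(n-1)^2/2}$. Summing over $n$ and over the balls gives both bounds. $\square$

Now fix $V$, and let $\eta$ be Poisson with intensity $\lambda'=r\lambda$, where $0\le r(z)\le e^{|v|}$. Suppose the solution from $(V,\eta_{0,0})$ exists almost surely. Put $S_t=S(X,[0,t])$ and $S_\infty=S(X,[0,\infty))$.

**Lemma 6.2.** *Let $0\le t\le\infty$.*

*i) Any gas which agrees with $\eta$ on $S_t$ produces the same $X$ and $Y^R$ up to time $t$.*

*ii) Given $\eta\cap S_t$, which determines $S_t$, the process $\eta\setminus S_t$ is Poisson with intensity $\lambda'$ on $\Lambda\setminus S_t$.*

**Proof.** An atom moves freely until it first comes within $R$ of the centre. The atoms which do so by time $t$ are therefore exactly those in $S_t$. The others may be changed arbitrarily outside $S_t$, and i) follows from uniqueness.

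Let $t<\infty$. For a finite set $\zeta$ of atoms, let $S_t(\zeta)$ be the dual set produced by $\zeta$ alone. By i), $\eta\cap S_t=\zeta$ if and only if $\zeta\subset\eta$, $\zeta\subset S_t(\zeta)$, and $\eta\setminus\zeta$ has no point in $S_t(\zeta)$. The Mecke formula gives
$$EG(\eta\cap S_t,\eta\setminus S_t)=\sum_{n\ge0}\frac1{n!}\int_{\zeta\subset S_t(\zeta)}e^{-\lambda'(S_t(\zeta))}\,EG\big(\zeta,\eta\setminus S_t(\zeta)\big)\,\lambda'^{\,n}(d\zeta). \tag{6.1}$$
This proves ii) for finite $t$. For $t=\infty$, apply martingale convergence to the conditional Laplace functionals of $\eta\setminus S_t$. $\square$

The lemma also holds backward in time, and from any starting time and position.

## 7 Absolute regularity

Let $d\ge3$ and $R>1$.

**Proposition 7.1.** *$\beta_R(L)<1$ for some integer $L$.*

**Proof.** *Step 1: an independent past and future.* Use Section 4 with $T=L$, taking $V,V'$ uniform in the unit ball. Let $D=S(\gamma,[0,L])$, a set of finite measure. Given $(V,V',s)$, let $\eta^-,\eta^+$ be independent Poisson processes with intensity $\lambda$ on $\Lambda\setminus D$. Put
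$$Y^-=(V,\eta^-_{0,0}),\qquad Y^+=(V',\eta^+_{L,q}).$$
These gases arise from full Poisson processes by conditioning on an event of positive conditional probability. Hence the law of $(Y^-,Y^+)$ is absolutely continuous with respect to $\mu\otimes\mu$.

Let $\gamma_-$ be the past path of $Y^-$, and let $\gamma_+(t)=q+X(t-L;Y^+)$. Define
$$S_-=S(\gamma_-,(-\infty,0]),\qquad S_+=S(\gamma_+,[L,\infty)).$$
Let $\ell^-_k$ be the length of $\gamma_-$ on $[-k-1,-k]$, and $\ell^+_k$ the length of $\gamma_+$ on $[L+k,L+k+1]$.

*Step 2: a bound on the speeds.* We show that
$$E(\ell_k^\pm)^2\le C\quad\text{uniformly in }k\text{ and }L. \tag{7.1}$$
Let $\tilde E$ refer to the same construction with $V'$ Maxwellian and $\eta^+$ Poisson on all of $\Lambda$. Under $\tilde E$ the state $Y^+$ has law $\mu$.

Conditioning on $\eta^+\cap D=\emptyset$ introduces the density $e^{\lambda(D)}\mathbf 1\{\eta^+\cap D=\emptyset\}$. By Lemma 6.2, given $(V,V',s)$ and $\eta^+\cap S_+$, this event has probability at most $e^{-\lambda(D\setminus S_+)}$. Therefore
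$$E(\ell^+_k)^2\le C\,\tilde E\Big[\mathbf 1\{|V'|\le1\}\,e^{\lambda(D\cap S_+)}(\ell_k^+)^2\Big].$$
When $|V'|\le1$ the path $\gamma$ has speed at most 1, so Lemma 6.1 gives
$$\lambda(D\cap S_+)\le C\sum_{j\ge0}(1+j)^{1-d}(1+\ell_j^+).$$
The weights are summable because $d\ge3$. Under $\tilde E$ the velocity is stationary and Gaussian at each time. By Jensen's inequality, the right-hand side has exponential moments of every order, bounded uniformly in $L$. The Cauchy–Schwarz inequality now gives (7.1) for $\ell_k^+$. The argument for $\ell_k^-$ is the same.

*Step 3: the past and future rarely share an atom.* By Lemma 6.1 and (7.1),
$$E\lambda(S_-\cap S_+)\le C\sum_{j,k\ge0}(L+j+k)^{-d}\le CL^{2-d}.$$
By Lemma 6.2 i), adding a point $z$ to $\eta^-$ does not affect whether $z\in S_-$. Also, $S_+$ is conditionally independent of $\eta^-$. The Mecke formula therefore bounds the mean number of points of $\eta^-$ in $S_-\cap S_+$ by $CL^{2-d}$. The same holds for $\eta^+$.

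Fix $L$ so large that, with probability at least $1/2$, neither process has a point in $S_-\cap S_+$. Call this event $G$.

*Step 4: joining the trajectories.* Set
$$\eta=(\eta^-\cap S_-)\cup(\eta^+\setminus S_-),\qquad Y^*=(V,\eta_{0,0}+y_u).$$
By Lemma 6.2, given $(V,V',s)$, the process $\eta$ is Poisson with intensity $\lambda$ on $\Lambda\setminus D$. So the joint law of $\eta$ and the variables of Section 4 is absolutely continuous with respect to the law in which $\eta$ is an independent full Poisson process. Hence $Y^*$ is admissible.

On $G$, the gas $\eta$ agrees with $\eta^-$ on $S_-$ and with $\eta^+$ on $S_+$, and it has no point in $D$. Choose $u$ so that $G$ and the conclusions of Lemma 4.1 hold together with probability at least $1/4$. On this event the molecule of $Y^*$ follows $\gamma_-$, $\gamma$ and $\gamma_+$ in turn. Its observations $Y^R(t)$ are those of $Y^-$ for $t\le0$, and those of $U(-L)Y^+$ for $t\ge L$.

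Thus, with positive probability, the pairs $(Y^*,Y^*)$ and $(Y^-,U(-L)Y^+)$ belong to the same sets of $\mathcal F^R_{\le0}\otimes\mathcal F^R_{\ge L}$. Their laws are absolutely continuous with respect to $\mu_\Delta$ and $\mu\otimes\mu$ respectively. So these two measures are not mutually singular on that $\sigma$-algebra, which means that $\beta_R(L)<1$. $\square$

**Proof of Theorem B.** We recall the zero–one argument for absolute regularity [Be, Br]. The $\sigma$-algebras $\mathcal G_n=\mathcal F^R_{\le-n}\otimes\mathcal F^R_{\ge n}$ decrease to a $\sigma$-algebra $\mathcal G_\infty$ invariant under $U(1)\times U(1)$. By reverse martingale convergence, $\beta_R(2n)$ tends to the total variation distance between $\mu_\Delta$ and $\mu\otimes\mu$ on $\mathcal G_\infty$.

Both measures are invariant, and both are ergodic by Theorem A. On $\mathcal G_\infty$ they are therefore equal or mutually singular. Since $\beta_R$ is nonincreasing, Proposition 7.1 excludes the second case. This proves i).

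It follows that $\bigcap_t\mathcal F^R_{\ge t}$ is trivial. For $f=d\mu_0/d\mu$ we get $E(f\mid\mathcal F^R_{\ge t})\to1$ in $L^1(\mu)$, which gives ii).

By i), every finite partition determined by some $Y^R(0)$ is weak Bernoulli for $U(t)$. It therefore generates a Bernoulli factor [FO]. An automorphism generated by an increasing sequence of Bernoulli factors is Bernoulli [O]. This proves iii). $\square$

## 8 Bounds for the displacement

We prove Theorem C, taking $R=1$ in Section 6.

### 8.1 The lower bound

Add a constant $\delta$, $|\delta|\le1$, to all velocities. By Galilean invariance this changes $X(t)$ into $X(t)+\delta t$. It multiplies the intensity by $r=e^{\delta\cdot v-|\delta|^2/2}$. By (6.1), the new law of $(V,\eta\cap S_t)$ has the following density with respect to the old one:
$$Z=e^{M\delta\cdot V-M|\delta|^2/2}\prod_{z\in\eta\cap S_t}r(z)\ \exp\Big(-\int_{S_t}(r-1)\,d\lambda\Big).$$
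The Mecke formula and Lemma 6.1 give, for $t\ge1$,
$$-E\log Z=\frac{M|\delta|^2}2+E\int_{S_t}(r-1-\log r)\,d\lambda\le C|\delta|^2t .$$
Take $|\delta|=c_1/\sqrt t$ with $c_1$ small. By Pinsker's inequality, the laws of $X(t)$ and $X(t)+\delta t$ are within $1/2$ in total variation. Hence
$$P\big(|X(t)|\ge c_1\sqrt t/2\big)\ge1/4,$$
and the lower bound follows.

### 8.2 The upper bound

We write $X(T)$ as a difference of a forward and a backward martingale, in the manner of [LyZ]; compare [ST] for $d=1$. The martingales count only those atoms which are too fast to collide twice. Below, $K_1,K_2,\dots$ are absolute constants. We may assume $M\ge32$, since otherwise the trivial bound suffices with $K\ge32$.

*Step 1: a speed limit.* Let $T\ge1$, and put
$$u^2=1+12M^{-1}\log T,\qquad G=\Big\{\sup_{[0,T]}|V(t)|\le u\Big\}.$$
If $G$ fails, then either $|V(T)|>u$, or some collision occurs with incoming speed $|V|>u$. The probability that $|V(0)|>u$ and a collision occurs within time $\epsilon$ is at most $C\epsilon\,E[1+|V|;\,|V|>u]$. Subdividing $[0,T]$ and using stationarity and Fatou's lemma, we get
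$$P(G^c)\le CTe^{-Mu^2/4}\le CT^{-2}. \tag{8.1}$$

*Step 2: a weight on collisions.* For a collision with normal $n$, let $a,b,a',b'$ be the components of $V,v,V',v'$ along $n$. By (2.1),
$$b=a-\tfrac{M+1}2(a-a'),\qquad b'=a+\tfrac{M-1}2(a-a').$$
Let $\varphi_M$ be the density of $N(0,1/M)$. For $a>a'$ set
$$\kappa(a,a')=\big(\tfrac{M+1}2\big)^2(a-a')\,\varphi_M(a)\varphi_1(b)=\big(\tfrac{M+1}2\big)^2(a-a')\,\varphi_M(a')\varphi_1(b').$$
The two expressions agree by conservation of energy.

Put $\Delta=8u/M$ and
$$\mathcal S=\{(a,a'):\ |a|,|a'|\le2u,\ \ \Delta<a-a'<4\Delta\}.$$
On $\mathcal S$ we have
$$b<-u,\qquad b'>u,\qquad|b|,|b'|\le19u. \tag{8.2}$$
Hence $\kappa\ge ce^{-K_1u^2}\max\{\varphi_M(a),\varphi_M(a')\}$ on $\mathcal S$.

We claim that, for bounded $f$,
$$\Big|\int_{-u}^ua\varphi_M(a)f(a)\,da\Big|^2\le Ce^{K_2u^2}\iint_{\mathcal S}\kappa(a,a')\,\big(f(a)-f(a')\big)^2da\,da'. \tag{8.3}$$
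Let $I_j=[j\Delta,(j+1)\Delta)$. The left side is unchanged by adding a constant to $f$, so assume that $f$ has mean zero on $I_0$.

If $I_j$ meets $[-u,u]$, join $j$ to $0$ by a nonempty chain of indices with steps of size 2 or 3, all of modulus at most $\max(|j|,3)$. The number of such $j$ and the lengths of the chains are bounded in terms of $M$. Points of consecutive intervals, taken in decreasing order, form pairs in $\mathcal S$. For $a\in I_j$ and any point $\tilde a$ of an interval of its chain,
$$|\tilde a|\le|a|+4\Delta,\qquad\text{so that}\qquad\varphi_M(a)\le e^{64u^2}\varphi_M(\tilde a).$$
Write $f(a)$ as the mean of the telescoping sum over independent uniform points of these intervals. The Cauchy–Schwarz inequality then bounds $\int_{I_j}\varphi_Mf^2$ by the right side of (8.3). Summing over $j$ and applying that inequality once more proves (8.3).

By (8.3) and the Riesz theorem there is a function $k$, vanishing outside $\mathcal S$, such that
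$$\iint k^2\kappa\le Ce^{K_2u^2} \tag{8.4}$$
and, for almost every $a\in[-u,u]$,
$$\int(k\kappa)(a,a')\,da'-\int(k\kappa)(a'',a)\,da''=a\varphi_M(a). \tag{8.5}$$
Give each collision the vector weight $h=k(a,a')\,n$.

*Step 3: two martingales.* The flux of free trajectories into a molecule with velocity $V$ is
$$\rho\,(a-b)_+\varphi_1(b)\,db\,dn\,dt=\rho\,\frac{\kappa(a,a')}{\varphi_M(a)}\,da'\,dn\,dt,\qquad a=V\cdot n .$$
By Lemma 6.2, the first collisions of the atoms after time 0 form a marked point process. Its intensity is this flux, restricted to the trajectories that have not met the molecule since time 0. Let $J^+$ be the compensated sum of $h$ over these collisions in $[0,T]$. The isometry for compensated point processes, stationarity and (8.4) give
$$E|J^+|^2\le CTe^{K_2u^2}.$$
Apply the same construction to the solution reversed in time, which has the same law. This gives a compensated sum $J^-$ over last collisions in $[0,T]$, with the same bound.

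On $G$, by (8.2), an atom whose collision has $(a,a')\in\mathcal S$ outruns the molecule along $n$ in both time directions. That collision is therefore both its first and its last in $[0,T]$. For the same reason, the restrictions on the two fluxes have no effect on $\mathcal S$. Thus on $G$ both point sums equal the sum of $h$ over all collisions.

By (8.5), the forward compensator minus the backward one is then
$$\rho\int_0^T\!\!\int_{|n|=1}n\,(V(t)\cdot n)\,dn\,dt=\rho|B_1|\,X(T),$$
where $|B_1|$ is the volume of the unit ball. Hence $\rho|B_1|X(T)=J^--J^+$ almost surely on $G$.

Finally, $E|X(T)|^4\le CT^4$ by stationarity. Together with (8.1), this gives
$$E|X(T)|^2\le CTe^{K_2u^2}+CT^2P(G^c)^{1/2}\le CT^{1+12K_2/M}. \qquad\square$$

## Appendix A. Construction of the dynamics

We prove Proposition 2.1. Fix $T$ and $R$, and take $Y\sim\mu$. Regard the molecule and the atoms in the cube $Q=[-L,L)^d$ as a finite system on a torus. This system is a billiard. Its solutions exist almost surely, and its Gibbs measure, seen from the molecule, is invariant [CFS, Ch. 6].

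Let $\ell_i$ be the distance travelled by particle $i$ during $[-T,T]$. Invariance and Jensen's inequality give
$$E\sum_ie^{\ell_i/2T}\le CL^d .$$
So, with probability tending to 1 as $L\to\infty$, every particle travels less than $L/8$. Also with probability tending to 1, no freely moving atom from outside $Q$ enters the ball of radius $L/2$ during $[-T,T]$.

On these two events, for large $L$, the atoms which come within $R$ of the molecule never reach the boundary of $Q$. Their motion and that of the molecule, together with free motion of all other atoms, form a solution of the infinite system on $[-T,T]$. Its observations $Y^R(t)$ agree with those on the torus. Letting $L\to\infty$ proves existence and the invariance of $\mu$. $\square$
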